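\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\Ric{\mathrm{Ric}}
\def\Rm{\mathrm{Rm}}
\def\Vol{\mathrm{Vol}}
\def\Hess{\mathrm{Hess}\,}
\def\tr{\mathrm{tr}}
\def\dv{\mathrm{div}}
\def\p{\partial}
\def\la{\lambda}
\def\ga{\gamma}
\def\om{\omega}
\def\si{\sigma}
\def\eps{\varepsilon}
\def\gt{\tilde{g}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cE{\mathcal{E}}
\def\cT{\mathcal{T}}
\def\cB{\mathcal{B}}
\def\cL{\mathcal{L}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Finite Determinacy of Ricci-Flat Metrics]{On Unique Continuation from Infinity and Finite Determinacy of Ricci-Flat Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Ricci-flat manifold $M$ with Euclidean volume growth and quadratic curvature decay is asymptotic to a cone, but the cone does not determine it. We prove that a finite order of its asymptotics does: there is an $N$ such that every complete Ricci-flat manifold which agrees with $M$ up to $O(r^{-N})$ at infinity is isometric to $M$. Nothing is assumed about the topology or holonomy of the second manifold, or about the rate at which $M$ approaches its cone. The proof rests on Carleman estimates for a mixed PDE-ODE system, which also give strong unique continuation from infinity on conical Ricci-flat ends.
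\end{abstract}
\maketitle

\section{Introduction}

We consider complete connected Riemannian manifolds $(M,g)$ of dimension $n\geq3$ with
\begin{equation}\label{class}
\Ric=0,\qquad \Vol\, B(o,r)\geq c\,r^n,\qquad |\Rm|\leq C r^{-2},
\end{equation}
where $r$ is the distance from a point $o$. The class contains the ALE gravitational instantons and the asymptotically conical Calabi--Yau, $G_2$ and $\mathrm{Spin}(7)$ manifolds. Each member is asymptotic to a unique cone with smooth cross-section \cite{CT,CM}. Many manifolds can share one cone, so it is natural to ask how much more information at infinity is needed to recover $M$. We say that $(\tilde M,\gt)$ \emph{agrees with $M$ to order $N$} if the complement of a compact subset of $M$ has an embedding $\Psi$ into $\tilde M$ with
\begin{equation}\label{agree}
|\nabla^k(\Psi^*\gt-g)|=O(r^{-N-k})\qquad\text{for every }k\geq0.
\end{equation}

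The question has been answered for the neighboring equations. A conformally compact Einstein metric is determined near infinity by its conformal boundary and one further coefficient \cite{Biquard,AH}. A conical shrinking soliton is determined by its cone \cite{KW}, and a conical expanding soliton by its cone and one further term \cite{Deruelle,DS}. The Ricci-flat case is different, because no finite order determines an end (Remark \ref{sharp}). The uniqueness theorems available here, such as \cite{Kronheimer,CH,KL}, assume that both metrics have special holonomy. For general Ricci-flat metrics the question has, to our knowledge, been open, even for agreement to infinite order over a curved cone.

We prove two results. First, \emph{two conical Ricci-flat ends which agree to infinite order are isometric near infinity} (Theorem \ref{local}). Second, and this is the main result, \emph{for every $M$ satisfying \eqref{class} there is a finite $N$ such that any complete Ricci-flat manifold agreeing with $M$ to order $N$ is isometric to $M$} (Theorem \ref{main}). The second manifold need not be close to $M$, or diffeomorphic to it, and the constants in \eqref{agree} are arbitrary. Thus the Eguchi--Hanson, Stenzel and Bryant--Salamon metrics, for instance, are each characterized among all complete Ricci-flat manifolds by a finite order of their asymptotics. The number $N$ comes from a compactness argument, and we do not compute it.

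Einstein metrics are real-analytic \cite{DK}, but this says little at infinity, where the rates of decay may be irrational or logarithmic. We use instead the idea by which Wong and Yu \cite{WY} proved strong unique continuation at an interior point. They fix a radial geodesic gauge, split the difference of two solutions into a part obeying an elliptic equation and a part obeying transport equations along the rays, and estimate the two with a common Carleman weight. Two new difficulties appear at infinity.

The first is that the curvature of the cone is critical. Near an interior point all lower order terms become small after scaling. On a conical end, viewed as a cylinder with axial variable $s=\log r$, they stay of size one, and a bounded non-symmetric potential can produce solutions that decay faster than every exponential \cite{Meshkov}. So the splitting has to be made in such a way that the critical terms form a symmetric operator. We write $g=dr^2+r^2\ga$ and $\gt=dr^2+r^2(\ga+h)$, and obtain schematically
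\[
\ddot h+(n-2)\dot h+\Delta h+2\mathring{R}h=w+\om\,(h+Dh),\qquad
\dot w=w+\om\,(h+\p h+\p^2h).
\]
Here $w$ is built from the trace and divergence of $h$, and $\om(s)$ is integrable. Integrability is all that our weight requires, and for the manifolds \eqref{class} it follows from the work of Colding and Minicozzi \cite{CM}.

The second difficulty is the passage from infinite to finite order. A sequence of manifolds that agree with $M$ to higher and higher order has no uniform curvature bound, and its limit could be singular. We exclude this by sweeping inward with mean convex hypersurfaces. At each point of the sweep, more than half of a small ball is already known to be isometric to a piece of the model, while a singular point would have density at most one half. The sequence therefore converges smoothly to $M$. Its normalized difference from $g$ then tends to a non-zero infinitesimal deformation, which the Carleman estimate forces to be trivial.

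Some of the ingredients have a history. Mixed PDE-ODE systems go back to \cite{Alexakis,AIK}, and were used for the Ricci flow in \cite{Kotschwar}. Our choice of unknowns, the metric and second fundamental form of a geodesic foliation, is closest to that of Biquard \cite{Biquard}. Weights whose convexity is matched to a summable perturbation are familiar from \cite{AN,KT}, and scalar equations on warped ends are treated in \cite{DPV}. The estimate of \cite{CM} was used to identify different scales of $M$ in \cite{Park}.

\section{Carleman Estimates and Decay}\label{carleman}

This section treats a model problem on half-cylinders $[\si,\infty)\times S$, where $S$ is a closed Riemannian manifold. The unknowns are sections of Euclidean vector bundles with metric connections, pulled back from $S$. A dot denotes $\p_s$, the symbol $\p$ denotes the covariant derivative along $S$, and $D=(\p_s,\p)$. We put $A_s=[s,s+1]\times S$. A section $u$ \emph{has order $N$} if $D^ku=O(e^{-Ns})$ for every $k$, with constants that may depend on $u$ and $k$.

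Fix a smooth function $\eps(s)>0$ with
\[
\int^\infty\eps\,ds<\infty,\qquad |\eps'|+|\eps''|\leq C\eps,
\]
a constant $\nu\geq0$, and an operator
\[
P=\p_s^2+2\nu\p_s+L_s .
\]
We assume that $L_s$ is a second order operator on $S$, symmetric on $L^2(S)$, and that $-L_s$ has a scalar, uniformly positive principal symbol. We also assume that the coefficients of $L_s$ are bounded in $C^1(S)$, and that those of $\dot L_s$ are $o(\eps(s))$ in $C^1(S)$.

Take $\si$ so large that $\int_\si^\infty\eps\leq1$, and take $\la\geq\nu$. On $[\si,\infty)$ define
\[
\om=\eps+e^{\si-s},\qquad \varphi'=\la\Big(1+\int_\si^s\om\Big),\qquad \varphi(\si)=0,\qquad \psi=\varphi+\nu(s-\si).
\]
Then $\om$ is bounded, $|\om'|+|\om''|\leq C\om$, $\varphi''=\la\om$ and $\la\leq\varphi'\leq\psi'\leq4\la$. Write $\|u\|_\psi=\|e^\psi u\|_{L^2([\si,\infty)\times S)}$ and
\[
\cE(u)=\la^{3/2}\|\om^{1/2}u\|_\psi+\la^{1/2}\|\om^{1/2}Du\|_\psi+\la^{-1/2}\|\om^{1/2}\p^2u\|_\psi .
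\]
All constants in this section are independent of $\si$ and $\la$.

\begin{lemma}\label{pde}
There are $\si_*$, $\la_0$ and $C$ such that, if $\si\geq\si_*$, $\la\geq\la_0$, and $u$ has order $5\la$ and vanishes near $s=\si$, then
\[
\cE(u)\leq C\|Pu\|_\psi .
\]
\end{lemma}

\begin{proof}
Put $f=e^\psi u$, which decays exponentially with all its derivatives. Then $e^\psi Pu=\mathsf Sf+\mathsf Af$, where
\[
\mathsf S=\p_s^2+\varphi'^2-\nu^2+L_s,\qquad \mathsf A=-2\varphi'\p_s-\varphi''
\]
are symmetric and antisymmetric respectively. In unweighted $L^2$ norms,
\[
\|e^\psi Pu\|^2=\|\mathsf Sf\|^2+\|\mathsf Af\|^2+\int 4\varphi''|\dot f|^2+(4\varphi'^2\varphi''-\varphi'''')|f|^2+2\varphi'\langle\dot L_sf,f\rangle .
\]
Integrate the last term by parts once on $S$. Given $\eta>0$, we obtain for large $\si_*$ and $\la_0$
\begin{equation}\label{comm}
\|e^\psi Pu\|^2\geq\|\mathsf Sf\|^2+3\la^3\|\om^{1/2}f\|^2-\eta\la\|\om^{1/2}\p f\|^2 .
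\end{equation}
Pairing $\mathsf Sf$ with $-\om f$ and using G\aa rding's inequality on $S$ gives
\begin{equation}\label{grad}
\|\om^{1/2}Df\|^2\leq C\la^2\|\om^{1/2}f\|^2+C\la^{-2}\|\mathsf Sf\|^2 .
\end{equation}
For small $\eta$ this absorbs the negative term in \eqref{comm}. Hence
\[
\|\mathsf Sf\|^2+\la^3\|\om^{1/2}f\|^2+\la\|\om^{1/2}Df\|^2\leq C\|e^\psi Pu\|^2 .
\]
The elliptic estimate for $\p_s^2+L_s$, applied to $\om^{1/2}f$, gives
\[
\|\om^{1/2}\p^2f\|\leq C\big(\|\mathsf Sf\|+\la^2\|\om^{1/2}f\|+\|\om^{1/2}Df\|\big).
\]
Since $e^\psi\dot u=\dot f-\psi'f$, the lemma follows.
\end{proof}

The estimate for the transport equations is elementary, and needs no cut-off at $s=\si$.

\begin{lemma}\label{ode}
If $w$ has order $5\la$, then $\la\|w\|_\psi\leq\|\dot w\|_\psi$.
\end{lemma}

\begin{proof}
Integration by parts gives
\[
-\int e^{2\psi}\langle w,\dot w\rangle=\int\psi'e^{2\psi}|w|^2+\frac12\int_{\{s=\si\}}|w|^2\geq\la\|w\|_\psi^2 .
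\]
Now apply the Cauchy--Schwarz inequality.
\end{proof}

Together the two lemmas turn a high order of decay, with unknown constants, into a uniform bound.

\begin{proposition}\label{model}
Given $C_0$, there are $N_0$ and $C$ with the following property. Let $\si\geq\si_*$, and let $u,w$ have order $N\geq N_0$ and satisfy, for $s\geq\si$,
\begin{equation}\label{system}
\left\{\begin{aligned}
|Pu|&\leq C_0\big(|w|+\om|u|+\om|Du|\big),\\
|\dot w|&\leq C_0\big(|w|+\om|u|+\om|\p u|+\om|\p^2u|\big).
\end{aligned}\right.
\end{equation}
Then for all $s\geq\si+1$,
\[
\|u\|_{L^2(A_s)}\leq Ce^{-N(s-\si-1)/6}\,\|u\|_{C^2(A_\si)} .
\]
\end{proposition}

\begin{proof}
Take $\la=N/5$. Let $\chi(s)$ be a fixed translate of a cut-off function, equal to $0$ near $\si$ and to $1$ for $s\geq\si+1$. Put $I=e^{\psi(\si+1)}\|u\|_{C^2(A_\si)}$. We use repeatedly that $\om\leq C\om^{1/2}$.

By Lemma \ref{ode} and the second inequality in \eqref{system}, for large $\la$,
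\[
\|w\|_\psi\leq C\la^{-1}\sum_{i\leq2}\|\om\,\p^iu\|_\psi\leq C\la^{-1/2}\cE(\chi u)+CI .
\]
By Lemma \ref{pde} and the first inequality,
\[
\cE(\chi u)\leq C\|w\|_\psi+C\la^{-1/2}\cE(\chi u)+CI .
\]
So $\cE(\chi u)\leq CI$ when $N_0$ is large. On $A_s$, for $s\geq\si+1$, we have $\om\geq e^{\si-s-1}$ and $\psi\geq\psi(\si+1)+\la(s-\si-1)$. Since $\la-\frac12\geq N/6$, the claim follows.
\end{proof}

\section{PDE-ODE System}

By a \emph{conical end} we mean $E=[r_0,\infty)\times S$, with $S$ closed and connected, carrying a metric
\[
g=dr^2+r^2\ga_s,\qquad s=\log r,
\]
such that $\ga_s$ converges smoothly to a metric $\ga_\infty$ and
\begin{equation}\label{dini}
\int^\infty\|\dot\ga\|_{C^k(A_s)}\,ds<\infty\qquad\text{for every }k.
\end{equation}
We use $\ga_\infty$ for the norms and for the derivative $\p$ of Section \ref{carleman}.

\begin{lemma}\label{end}
If $(M,g)$ satisfies \eqref{class}, then the complement of a bounded set in $M$ is a conical end.
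\end{lemma}

\begin{proof}
By the splitting theorem $M$ has one end. Let $b^{2-n}$ be the Green's function with pole $o$, normalized so that $b$ is asymptotic to the distance from $o$. The tangent cones at infinity are smooth away from the vertex. Hence $|\nabla b|\to1$, and near infinity $|\nabla^kb|\leq C_kb^{1-k}$ and $|\nabla^k\Rm|\leq C_kb^{-2-k}$. Let
\[
B=\Hess b^2-2|\nabla b|^2g
\]
be the trace-free Hessian of $b^2$. Colding and Minicozzi \cite[\S2]{CM} prove that, for some $\beta>0$ and all large $R$,
\begin{equation}\label{loj}
\int_{\{b\geq R\}}b^{-n}|B|^2\leq C(\log R)^{-1-\beta}.
\end{equation}

Call a function \emph{summable} if its suprema over the annuli $\{e^j\leq b\leq e^{j+1}\}$ lie in $\ell^\theta$ for some $\theta<1$. Convolution in $\log b$ with an exponentially decaying kernel preserves this property. By \eqref{loj} and H\"older's inequality on the blocks $J\leq j<2J$, the $L^2$ means of $B$ over the annuli lie in $\ell^\theta$ whenever $\theta(1+\beta/2)>1$. Interpolating with the bounds on higher derivatives, we find that $e_0=|B|+b|\nabla B|$ is summable.

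Let $V=b\nabla b/|\nabla b|^2$. Since $\nabla|\nabla b|^2=B(\nabla b)/b$, we have $\nabla V=\mathrm{Id}+O(e_0)$ and $b|\nabla^2V|=O(e_0)$. Therefore $b\,|\Rm(\cdot,\cdot)V|=O(e_0)$.

Follow the outward normal geodesics from $\{b=r_0\}$, with $r_0$ large, and let $r-r_0$ be their arc length. Along them $\nabla_{\p_r}(V-r\p_r)=O(e_0)$, and initially $|V-r\p_r|=o(r_0)$. It follows that $|V/r-\p_r|$ is small and summable. In particular $b$ increases along the geodesics and is comparable to $r$, and $r^2|\Rm(\cdot,\cdot)\p_r|$ is small and summable.

The tensor $\cT=\Hess(r^2/2)-g$ is initially small and obeys the Riccati equation
\[
r\nabla_{\p_r}\cT=-\cT-\cT^2-r^2\Rm(\cdot,\p_r)\p_r .
\]
So it stays small and is summable. There are no focal points. The normal exponential map is thus a proper local diffeomorphism onto $\{b\geq r_0\}$, and it has degree one because $b$ increases along the geodesics.

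Differentiating the Riccati equation $k$ times gives
\[
\p_s\big|r^k\nabla^k\cT\big|\leq-\tfrac12\big|r^k\nabla^k\cT\big|+C_k
\]
once the lower derivatives are bounded. By induction all the $r^k\nabla^k\cT$ are bounded, and by interpolation they are summable. Finally $\dot\ga=2r^{-2}\cT$ on the level sets of $r$. Integrating in $s$, one derivative at a time, gives the smooth convergence of $\ga_s$ and \eqref{dini}.
\end{proof}

The same proof applies to any end that converges smoothly to a cone at a polynomial rate, with $b$ the radial function of the cone.

From now on $(E,g)$ is a Ricci-flat conical end. We first put a second metric in the same radial gauge.

\begin{lemma}\label{gauge}
There is an $N_0$, depending only on $g$, such that the following holds. If $\gt$ is a metric on $E$ satisfying \eqref{agree} with $\Psi=\mathrm{id}$ and $N\geq N_0$, then a neighborhood of infinity has an embedding $F$ into $E$, differing from the identity of the cylinder by a term of order $N$, such that
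\begin{equation}\label{radial}
F^*\gt=dr^2+r^2(\ga+h).
\end{equation}
Here $h$ is tangent to $S$ and has order $N$. The map $F$ does not depend on the choice of $N$.
\end{lemma}

\begin{proof}
Relative to the product connection of the cylinder, the Christoffel symbols of $g=e^{2s}(ds^2+\ga)$ are bounded with all their derivatives. Those of $\gt$ differ from them by a term of order $N$. For $y\in S$ we look for a $\gt$-geodesic with affine parameter $e^s$, written in a chart as $(s,y)+z(s)$. The pair $Z=(z,\dot z)$ must solve an equation $\dot Z=G(s,y,Z)$, where $G(s,y,0)$ has order $N$ and $G$ has bounded derivatives for $|Z|\leq1$. For large $s$ its Lipschitz constant is bounded in terms of $g$ alone.

If $N$ exceeds twice this constant, then $Z=-\int_s^\infty G$ has a unique solution with $Z=O(e^{-Ns})$, by contraction. Differentiating the equation shows that $Z$ is smooth in $y$ and has order $N$. Let $F(s,y)$ be the resulting geodesic. Then $F$ is an embedding near infinity. The speed $|\p_rF|_{\gt}$ is constant in $r$ and tends to $1$. By the Gauss lemma $\gt(\p_rF,\p_yF)$ is constant in $r$, and it is $O(r^{1-N})$. This proves \eqref{radial}.
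\end{proof}

We now derive the system. Put $W=\frac12\ga^{-1}\dot\ga$, so that the level sets of $r$ have shape operator $(\mathrm{Id}+W)/r$. The equation $\Ric(g)=0$ is equivalent to
\begin{align}
\tr\dot W+\tr W+\tr(W^2)&=0,\label{ray}\\
\dv_\ga W-d\,\tr W&=0,\label{cod}\\
\dot W+(n-2)W+(\tr W)(\mathrm{Id}+W)&=\ga^{-1}\Ric(\ga)-(n-2)\mathrm{Id}.\label{evo}
\end{align}

To choose $\eps$, take an increasing unbounded function $m\geq1$ such that $m(t)\|\dot\ga\|_{C^4(A_t)}$ is still integrable, and set
\[
\eps(s)=\int_{\log r_0}^\infty e^{-\sqrt{1+(s-t)^2}}\Big(m(t)\|\dot\ga\|_{C^4(A_t)}+e^{-t}\Big)dt .
\]
This function has the properties required in Section \ref{carleman}, and $D^k\dot\ga=o(\eps)$ for $k\leq4$. We enlarge $\si_*$ whenever convenient. In particular we assume that $\si_*\geq\log r_0+1$, and that the level sets with $s\geq\si_*$ are strictly convex.

Let $\gt=dr^2+r^2\tilde\ga$, with $\tilde\ga=\ga+h$, be a second Ricci-flat metric on $\{s\geq\si\}$. Suppose that
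\begin{equation}\label{small}
|D^kh|\leq\delta e^{\si-s}\qquad\text{for }k\leq5\text{ and }s\geq\si,
\end{equation}
where $\delta>0$ is fixed so small that $\tilde\ga\geq\ga/2$. We write $\cO_k$ for any tensor whose derivatives up to order $k$ are bounded by $C\om$, with $C$ depending only on $g$, and $*$ for a contraction. Then $W$ and $\tilde W$ are $\cO_4$, and
\begin{equation}\label{dW}
\tilde W-W=\tfrac12\ga^{-1}\dot h+\cO_4*h .
\end{equation}
Put
\[
t=\tr_\ga h,\qquad v=\dv_\ga h-dt,\qquad q=2\,\tr(\tilde W-W)=\dot t+\cO_4*h .
\]

Subtract the two copies of \eqref{ray} and use \eqref{dW}. This gives
\[
\dot q+q=-2\,\tr\big((\tilde W+W)(\tilde W-W)\big)=\p_s(K*h)+\cO_3*h
\]
for some $K=\cO_4$. In terms of $p=q-K*h$ we get two transport equations,
\begin{equation}\label{tp}
\dot p=-p+\cO_3*h,\qquad \dot t=p+\cO_4*h .
\end{equation}

Next subtract the two copies of \eqref{cod}. The difference of the two connections acts on $\tilde W=\cO_4$, and commuting $\p_s$ with $\dv_\ga$ and $\tr_\ga$ produces coefficients involving $\dot\ga$ and $\p\dot\ga$. Hence
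\begin{equation}\label{tv}
\dot v=\cO_3*h+\cO_3*\p h .
\end{equation}

For \eqref{evo} we use the formula
\begin{align*}
\Ric(\tilde\ga)-\Ric(\ga)={}&-\tfrac12\Delta h-\mathring Rh+\tfrac12(\Ric\circ h+h\circ\Ric)\\
&+\mathrm{Sym}\nabla\dv h-\tfrac12\nabla^2t+Q .
\end{align*}
All operators here are those of $\ga_s$, and $\mathring R$ is the usual symmetric action of the curvature on symmetric $2$-tensors. The remainder satisfies $|Q|\leq C(|h||\p^2h|+|\p h|^2+|h|^2)$, which is at most $C\om(|h|+|\p h|)$ by \eqref{small}. By \eqref{evo}, $\Ric(\ga)=(n-2)\ga+\cO_0$. So the terms containing $\Ric$ cancel, up to $\cO_0*h$, against the variation of $\ga^{-1}$. The result is
\begin{equation}\label{ell}
\ddot h+(n-2)\dot h+\Delta h+2\mathring Rh=2\,\mathrm{Sym}\nabla v+\nabla^2t-p\,\ga+\cO_0*h+\cO_0*Dh .
\end{equation}

Let $J_s$ be the pointwise map, built from the positive square root of $\ga_\infty^{-1}\ga_s$ and the ratio of volume elements, that is unitary from the $L^2$ space of $\ga_s$ to that of $\ga_\infty$. Set
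\begin{gather*}
u=J_sh,\qquad L_s=J_s(\Delta+2\mathring R)J_s^{-1},\qquad \nu=\tfrac{n-2}2,\\
w=(p,\p p,\p^2p,\ t,\p t,\p^2t,\ v,\p v).
\end{gather*}
Then $L_s$ satisfies the hypotheses of Section \ref{carleman}, and the derivatives of $J_s$ in $s$ contribute only terms $\cO_0*h+\cO_0*\dot h$. Differentiate \eqref{tp} twice and \eqref{tv} once along $S$. Together with \eqref{ell}, this shows that $(u,w)$ satisfies \eqref{system}, with $C_0$ depending only on $g$.

\begin{proposition}\label{decay}
Let $\si\geq\si_*$, and let $\gt=dr^2+r^2(\ga+h)$ be Ricci-flat on $\{s\geq\si\}$. Suppose that $h$ has order $N$ and satisfies \eqref{small}. Then, for $s\geq\si+1$:
\begin{enumerate}
\item[(a)] if $N\geq N_0$, then $\|h\|_{L^2(A_s)}\leq Ce^{-N(s-\si-1)/6}\|h\|_{C^2(A_\si)}$;
\item[(b)] if $N\geq N_k$, then $\|h\|_{C^k(A_s)}\leq C_ke^{-c_kN(s-\si-1)}$.
\end{enumerate}
The constants $N_0,C,N_k,C_k$ and $c_k>0$ depend only on $g$ and $k$.
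\end{proposition}

\begin{proof}
Part (a) is Proposition \ref{model}. For (b), call a quantity \emph{negligible} if for $s\geq\si+1$ it is bounded by $Ce^{-cN(s-\si-1)}$, with $C,c>0$ independent of $N$, $\si$ and $h$. By (a), \eqref{small} and interpolation, $h$ is negligible in $C^2$. For the higher derivatives we turn to the curvature.

By \eqref{small}, $|\widetilde\Rm|\leq Cr^{-2}$. The local derivative estimates for Ricci-flat metrics give $|\tilde\nabla^l\widetilde\Rm|\leq C_lr^{-2-l}$ for $s\geq\si+1$. Regard
\[
U_l=r^{-2}\big(\tilde\nabla^l\widetilde\Rm-\nabla^l\Rm\big)
\]
as a covariant tensor on the cylinder. Then $U_0$ is negligible, $D^2U_l$ is bounded, and
\[
U_{l+1}=DU_l+O(|U_l|+|h|+|Dh|).
\]
Interpolation on $A_s$ gives $\sup|DU_l|\leq C(\sup|U_l|)^{1/2}$. By induction every $U_l$ is negligible.

Both metrics satisfy the Jacobi equation
\[
\ddot\ga+\dot\ga-\tfrac12\dot\ga\ga^{-1}\dot\ga=-2\,\Rm(\cdot,\p_r,\p_r,\cdot).
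\]
Suppose that $h$ and $\dot h$ are negligible in $C^{k-1}$, as they are for $k=2$. Subtract the two Jacobi equations and apply $D^k$. The tensor $D^kU_0$ equals $U_k$, plus negligible terms, plus a term linear in $D^kh$ with bounded coefficients. So $Y=(D^kh,D^k\dot h)$ satisfies $|\dot Y|\leq C_k|Y|+(\text{negligible})$. Since $Y=O(e^{-Ns})$, we may integrate from infinity when $N$ is large, and $Y$ is negligible. This completes the induction.
\end{proof}

Strong unique continuation from infinity follows at once.

\begin{theorem}\label{local}
Let $(E,g)$ be a Ricci-flat conical end. Let $\gt$ be a Ricci-flat metric on $E$ with $|\nabla^k(\gt-g)|=O(r^{-N})$ for all $k$ and $N$. Then a neighborhood of infinity has an embedding $F$ into $E$, equal to the identity to infinite order, with $F^*\gt=g$.
\end{theorem}

\begin{proof}
Take $F$ and $h$ from Lemma \ref{gauge}, and choose $\si\geq\si_*$ so large that \eqref{small} holds. Letting $N\to\infty$ in Proposition \ref{decay}(a) gives $h=0$ for $s>\si+1$.
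\end{proof}

\section{Finite Determinacy}

In this section $(M,g)$ satisfies \eqref{class}, and $E$ is the end provided by Lemma \ref{end}.

Let $X$ be a pointed Gromov--Hausdorff limit of complete Ricci-flat $n$-manifolds whose asymptotic volume ratios have a positive lower bound. Let $v_n$ be the volume of the Euclidean unit ball. We use the following facts from \cite{Anderson,CC,CN}.
\begin{itemize}
\item The regular set $\cR\subset X$ is open and dense. It is a smooth Ricci-flat manifold, the convergence is smooth on it, and its length metric is the restriction of the metric of $X$.
\item The ratio $\Vol\, B(x,\rho)/(v_n\rho^n)$ is non-increasing in $\rho$. Its limit as $\rho\to0$ is the density $\Theta(x)$.
\item Tangent cones of $X$ are metric cones, and are again limits of this kind. The convergence to them is smooth on their regular sets, and $x\in\cR$ exactly when a tangent cone at $x$ is $\mathbb R^n$.
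\item The singular set has codimension at least four.
\end{itemize}

\begin{lemma}\label{gap}
If $\Theta(x)>\frac12$, and the curvature of $\cR$ is bounded near $x$, then $x\in\cR$.
\end{lemma}

\begin{proof}
Every iterated tangent cone at $x$ has a flat regular set, and by volume comparison it has density at least $\Theta(x)$ at every point. Suppose that $x$ is singular. Taking tangent cones repeatedly at singular points, we reach a cone $\mathbb R^k\times C(Z)$ that is singular exactly along $\mathbb R^k$. Here $Z$ is a closed connected manifold of constant curvature one, of dimension at least three. So $Z$ is a quotient of a sphere by a non-trivial group, and the density at the vertex is at most $\frac12$. This is a contradiction.
\end{proof}

The next proposition says that such a limit can fill in the end of $M$, or of its cone, in only one way. We use that Ricci-flat metrics are analytic \cite{DK}. Consequently a local isometry can be continued along any path for as long as its image stays in a compact part of the target \cite{Myers}.

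\begin{proposition}\label{fill}
Let $Y$ be either $M$ or the cone $((0,\infty)\times S,\ dr^2+r^2\ga_\infty)$. Let $U=\{r>R\}\subset Y$, where the level sets $\{r=R'\}$, $R'\geq R$, are strictly convex. Then every injective local isometry $\iota:U\to\cR$ extends to an injective local isometry $Y\to\cR$. If $Y=M$, the extension is an isometry onto $X$.
\end{proposition}

\begin{proof}
Let $d$ be the distance from $U'=\{r>R+1\}$, and put $Y_a=\{d<a\}$. Let $a\geq1$ be maximal such that $\iota$ extends to an injective local isometry on the connected set $Y_a$. Suppose that $Y_a\neq Y$. Then $\Sigma=\{d=a\}$ is compact and non-empty. We show that $\iota$ extends further.

\emph{Step 1: a domain filling more than half a ball.} Let $y\in\Sigma$, and let $c$ be a shortest geodesic from $y$ to $\p U'$. Bend $\p U'$ slightly into $U'$ near the endpoint of $c$, keeping it tangent there and strictly convex. The distance from the bent hypersurface, measured along geodesics near $c$, is a smooth function $f$ near $y$. It satisfies $f\geq d$ and $f(y)=a$. Since $\Ric=0$, the Riccati equation gives $\Delta f(y)<0$.

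The domain $G_c=\{f<a\}$ lies in $Y_a$. In normal coordinates at $y$ it has the form $\{x_n>\phi(x')\}$, with $\phi(0)=0$, $d\phi(0)=0$ and $\Delta\phi(0)<0$. Hence, for some $c_0>0$,
\begin{equation}\label{half}
\Vol\big(G_c\cap B(y,\rho)\big)=\tfrac12v_n\rho^n+c_0\rho^{n+1}+O(\rho^{n+2}).
\end{equation}
Each $x\in G_c$ is joined to $y$ by the path
\[
\tau\mapsto\tau x+\big(\phi(\tau x')-\tau\phi(x')\big)e_n,\qquad 0<\tau\leq1,
\]
which lies in $G_c$ and has length $|x|+O(|x|^3)$.

\emph{Step 2: the image point is regular.} As points of $G_c$ tend to $y$, their images tend to a point $x_c\in X$. Since $\iota$ is injective, Step 1 gives $\Vol\, B(x_c,\rho)>\frac12v_n\rho^n$ for small $\rho$. By monotonicity $\Theta(x_c)>\frac12$.

Every point of $\cR$ near $x_c$ is joined by a short path in $\cR$ to the image of a point near $y$. Continuing $\iota^{-1}$ along this path shows that the curvature at its endpoint equals that of $Y$ at a point near $y$. So Lemma \ref{gap} applies, and $x_c\in\cR$. By analyticity, $\iota|_{G_c}$ extends to an isometry $\iota_c$ of a ball around $y$.

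\emph{Step 3: the extensions are compatible.} By \eqref{half}, any two of the domains $G_c$ meet arbitrarily close to $y$. So all the $\iota_c$ have the same germ $\iota_y$, defined on some ball $B(y,2\rho_1)$ with $\rho_1<a$.

We claim that $\iota_y=\iota$ at all points of $Y_a$ near $y$. Each shortest geodesic $c$ starts into $G_c$, and $c((0,\rho_1])\subset Y_a$, so $\iota=\iota_y$ near $c(\rho_1)$. If $y_i\in Y_a$ tend to $y$, then their shortest geodesics $c_i$ to $\p U'$ subconverge to such a $c$. For large $i$ the segment $c_i([0,\rho_1])$ lies in $Y_a\cap B(y,2\rho_1)$ and ends where $\iota=\iota_y$. Hence $\iota=\iota_y$ near $y_i$, which proves the claim.

Choose $\rho_y$ so that $\iota_y=\iota$ on $Y_a\cap B(y,3\rho_y)$. If $B(y,\rho_y)$ meets $B(y',\rho_{y'})$ and $\rho_{y'}\leq\rho_y$, then $\iota_y$ and $\iota_{y'}$ are both defined on $B(y',\rho_{y'})$. They agree on its intersection with $Y_a$, hence on all of it. So $\iota$ extends to a local isometry on $Y_{a+\eta}$ for some $\eta>0$.

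\emph{Step 4: injectivity.} Suppose that two distinct points of $\{d\leq a\}$ have the same image. Small disjoint balls around them are then mapped onto the same ball of $\cR$. By \eqref{half}, $Y_a$ occupies more than half of each, which contradicts injectivity on $Y_a$. So $\iota$ is injective on $\{d\leq a\}$.

Moreover $\iota(y)$ leaves every bounded set as $r(y)\to\infty$. Indeed, $\iota$ maps the ball of radius $r(y)/2$ around $y$ onto a ball of the same radius, which misses the image of a fixed point. By compactness and local injectivity, $\iota$ is therefore injective on $Y_{a+\eta}$ after decreasing $\eta$. This contradicts the choice of $a$.

Finally, if $Y=M$, then $\iota(M)$ is open and complete in the connected set $\cR$. Thus $\iota(M)=\cR=X$.
\end{proof}

Now let $(M_j,g_j)$ be complete connected Ricci-flat manifolds that agree with $M$ to order $N_j\to\infty$. Compose the given embeddings with the maps of Lemma \ref{gauge}. This gives maps $F_j$ near infinity that send the rays of $E$ to geodesics. By completeness they extend to $F_j:E\to M_j$, and
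\[
F_j^*g_j=dr^2+r^2(\ga+h_j)
\]
on all of $E$. The tensor $h_j$ has order $N_j$, although $\ga+h_j$ could degenerate away from infinity.

Extend $r$ to a positive function on $M$. We write $C^k_{-\tau}$ for the space of tensors with $|\nabla^iT|=O(r^{-\tau-i})$ for $i\leq k$, and $C^{k,\alpha}_{-\tau}$ for the corresponding H\"older space.

\begin{proposition}\label{conv}
Put $\si_1=\si_*+1$. Along a subsequence, $h_j$ satisfies \eqref{small} with $\si=\si_1$, and there are diffeomorphisms $\Phi_j:M\to M_j$, equal to $F_j$ on $\{s\geq\si_1\}$, such that $\Phi_j^*g_j-g\to0$ in $C^k_{-2}(M)$ for every $k$.
\end{proposition}

\begin{proof}
Call $\si\geq\si_*$ admissible for $j$ if $F_j$ is injective on $\{s>\si\}$ and $h_j$ satisfies \eqref{small}. The admissible values form a closed half-line $[\si_j,\infty)$. By Proposition \ref{decay}(b), for every $k$,
\begin{equation}\label{tail}
\sup_{s\geq\si_j+2}e^{2(s-\si_j)}|D^kh_j|\longrightarrow0 .
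\end{equation}

The asymptotic volume ratio of $M_j$ is at least that of $M$. Base the manifolds $(M_j,e^{-2\si_j}g_j)$ at points of $F_j(\{s=\si_j+3\})$. A subsequence converges to a space $X$ as above. We may assume that $\si_j$ either converges or tends to infinity. Then $(M,e^{-2\si_j}g)$ converges to $Y$, which is a rescaling of $M$ in the first case and the cone in the second.

By \eqref{tail}, the rescaled maps $F_j$ subconverge smoothly on $\{s-\si_j>2\}$ to an injective local isometry $\iota$ into $\cR$. By Proposition \ref{fill}, $\iota$ extends to an injective local isometry $Y\to\cR$. The manifolds converge smoothly near its image, and geodesics depend smoothly on their initial data. So $F_j\to\iota$ smoothly on every region $-1\leq s-\si_j\leq\Lambda$.

It follows that $h_j\to0$ smoothly on these regions, and that $F_j$ is injective on each of them for large $j$. The image of $\{s\geq\si_j+\Lambda\}$ is far from the base point when $\Lambda$ is large, so $F_j$ is injective on $\{s\geq\si_j-1\}$. Together with \eqref{tail}, this shows that $\max(\si_*,\si_j-1)$ is admissible for large $j$. Hence $\si_j=\si_*$.

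In particular $Y$ is a rescaling of $M$, so $X=Y$, and $M_j$ converges smoothly to $M$. This gives embeddings of $M\setminus\{s>\si_1\}$ into $M_j$ under which the metrics converge to $g$. On $\{\si_*\leq s\leq\si_1\}$ they differ from $F_j$ by maps tending smoothly to the identity. Interpolating there, we get local diffeomorphisms $\Phi_j:M\to M_j$. The pulled back metrics converge as claimed, by \eqref{tail}. They are complete, so $\Phi_j$ is a covering. A point far out on the end of $M_j$ has exactly one preimage, so $\Phi_j$ is a diffeomorphism.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $(M,g)$ be a complete connected manifold of dimension $n\geq3$ satisfying \eqref{class}. There is a number $N=N(M,g)$ with the following property. If $(\tilde M,\gt)$ is a complete connected Ricci-flat $n$-manifold that agrees with $M$ to order $N$ through an embedding $\Psi$, then there is an isometry $f:M\to\tilde M$ with $\mathrm{dist}(f,\Psi)=O(r^{1-N})$.
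\end{theorem}

\begin{proof}
Suppose not. Then there is a sequence $(M_j,g_j)$ as above such that no $F_j$ coincides near infinity with an isometry $M\to M_j$. By Proposition \ref{conv} we may regard the $g_j$ as metrics on $M$ converging to $g$, with $g_j-g=r^2h_j$ on $E_1=\{s\geq\si_1\}$.

\emph{Step 1: the Bianchi gauge.} Let $\cB H=\dv H-\frac12d\,\tr H$ and $\Delta_L=\Delta+2\mathring R$, where the operators are now those of $g$. Since $g$ is Ricci-flat, $\cB(\cL_\xi g)=\Delta\xi$. Fix $\alpha\in(0,1)$, $\ell=24$ and $\tau\in(1,2)$. We use two standard facts.

First, $\Delta:C^{\ell+1,\alpha}_{1-\tau}\to C^{\ell-1,\alpha}_{-1-\tau}$ is an isomorphism on vector fields. This follows from Kato's inequality and the barrier $r^{1-\tau}$, because $2-n<1-\tau<0$. Second, if $\tau$ avoids a discrete set, as we assume, there is a compact set $K_0$ with
\begin{equation}\label{fred}
\|H\|_{C^{\ell,\alpha}_{-\tau}}\leq C\Big(\|\Delta_LH\|_{C^{\ell-2,\alpha}_{-\tau-2}}+\sup_{K_0}|H|\Big).
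\end{equation}
This is the H\"older form of the estimate for operators asymptotic to a conical one \cite{LM}.

By the first fact and the inverse function theorem, there are vector fields $\zeta_j\to0$ in $C^{\ell+1,\alpha}_{1-\tau}$ and tensors $H_j\to0$ in $C^{\ell,\alpha}_{-\tau}$ such that
\[
g_j=(\exp\zeta_j)^*(g+H_j),\qquad \cB H_j=0 .
\]
Put $\mu_j=\|H_j\|_{C^{\ell,\alpha}_{-\tau}}$. Since $g+H_j$ is Ricci-flat, $\Delta_LH_j=O(\mu_j^2)$ in $C^{\ell-2,\alpha}_{-\tau-2}$.

\emph{Step 2: comparison of the two gauges.} In this step norms are taken over $E_1$. There we have
\begin{equation}\label{expand}
r^2h_j=H_j+\cL_{\zeta_j}g+Q_j,\qquad
\|Q_j\|_{C^5_{-\tau}}\leq C\|\zeta_j\|_{C^6_{1-\tau}}\Big(\|\zeta_j\|_{C^6_{1-\tau}}+\mu_j\Big).
\end{equation}
Let $a_j=\|\zeta_j\|_{C^0_{1-\tau}}$. Interpolation with the $C^{24}$ bound gives $\|\zeta_j\|_{C^6_{1-\tau}}\leq Ca_j^{3/4}$.

For a vector field $\zeta=\zeta^r\p_r+Z$ with $Z$ tangent to $S$, and for $V$ tangent to $S$,
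\[
(\cL_\zeta g)(\p_r,\p_r)=2\p_r\zeta^r,\qquad (\cL_\zeta g)(\p_r,V)=r^2\ga(\p_rZ,V)+V\zeta^r .
\]
Since $\tau>1$, these equations can be integrated from infinity, first for $\zeta^r$ and then for $Z$. For $\zeta\in C^6_{1-\tau}$ this gives
\[
\|\zeta\|_{C^4_{1-\tau}}\leq C\|(\cL_\zeta g)(\p_r,\cdot)\|_{C^5_{-\tau}} .
\]
Now $h_j(\p_r,\cdot)=0$, so \eqref{expand} yields
\[
a_j\leq\|\zeta_j\|_{C^4_{1-\tau}}\leq C\big(\mu_j+a_j^{3/2}\big).
\]
As $a_j\to0$, we conclude that for large $j$
\begin{equation}\label{lin}
\|\zeta_j\|_{C^4_{1-\tau}}\leq C\mu_j,\qquad \|Q_j\|_{C^5_{-\tau}}\leq C\mu_j^{3/2},\qquad \|h_j\|_{C^2(A_{\si_1})}\leq C\mu_j .
\end{equation}
If $\mu_j=0$, then $\exp\zeta_j$ is an isometry from $g_j$ to $g$ that equals the identity on $E_1$, contrary to our assumption. So $\mu_j>0$.

\emph{Step 3: the limit.} Along a subsequence, $H_j/\mu_j$ converges locally on $M$ to a tensor $H$ with $\Delta_LH=0$ and $\cB H=0$. By \eqref{fred}, $H\neq0$. By \eqref{lin} we may also assume that $\zeta_j/\mu_j$ converges in $C^3_{\mathrm{loc}}(E_1)$ to a vector field $\zeta=O(r^{1-\tau})$.

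Proposition \ref{decay}(a) and \eqref{lin} give, for $s\geq\si_1+2$,
\[
\|h_j\|_{L^2(A_s)}\leq Ce^{-N_j/6}\mu_j=o(\mu_j).
\]
Dividing \eqref{expand} by $\mu_j$ and passing to the limit, we obtain
\begin{equation}\label{kill}
\cL_\zeta g=-H\qquad\text{on }\{s>\si_1+2\}.
\end{equation}

The tensor $H$ is analytic. Equation \eqref{kill} implies $\nabla^2\zeta=\Rm*\zeta+\nabla H*g$, which is a linear ODE for $(\zeta,\nabla\zeta)$ along each curve. So, as for Killing fields \cite{Nomizu}, $\zeta$ continues analytically along every path in $M$ as a solution of \eqref{kill}.

The continuation is single-valued, because $\pi_1(E)\to\pi_1(M)$ is onto. If it were not onto, the covering associated with its image would contain a copy of $E$, separated by a compact hypersurface from the other lifts of $E$. By the splitting theorem this covering would be the product of a line and a compact manifold, which is incompatible with the volume growth of $E$.

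Thus \eqref{kill} holds on all of $M$, and $\Delta\zeta=-\cB H=0$. The function $|\zeta|^2$ is subharmonic and tends to zero at infinity. Hence $\zeta=0$ and $H=0$, a contradiction.
\end{proof}

Taking $\tilde M=M$, we see in particular that every diffeomorphism of the end which preserves $g$ to order $N$ is asymptotic to an isometry of $M$.

\begin{remark}\label{sharp}
The Gibbons--Hawking metrics show the limits of both theorems. They are built from a harmonic function $V$ on a domain in $\mathbb R^3$, and on an ALE end $|x|$ is comparable to $r^2$.

If $Y_l$ is a spherical harmonic of degree $l\geq2$, then $V=\frac1{2|x|}+Y_l|x|^{-l-1}$ gives a non-flat end that agrees with $\mathbb R^4$ to order $2l$. So no finite order suffices in Theorem \ref{local}, and completeness is essential in Theorem \ref{main}.

Next take $V=\sum_{i=1}^k\frac1{2|x-p_i|}$, where the $p_i$ lie on a line, at the roots of a polynomial of degree $k$ with simple real roots. A small change in the constant term preserves the first $k-1$ power sums of the roots, and so changes $V$ by $O(|x|^{-k-1})$. This produces complete metrics that agree to order $2k$ and are in general not isometric \cite{Kronheimer}. So the number $N$ in Theorem \ref{main} cannot be bounded in terms of the dimension alone.
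\end{remark}

\end{document}
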